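\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dep}{\mathrm{depth}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}

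\title[Polynomially many totally geodesic surfaces]{Polynomially many totally geodesic surfaces in a non-arithmetic cusped hyperbolic 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-arithmetic cusped hyperbolic 3-manifold $M$ of finite volume contains at most $\vol(M)^{c}$ totally geodesic surfaces, for a universal constant $c$. The surfaces may be immersed and of any Euler characteristic, and the bound holds for the sum of their areas. In particular, for every hyperbolic knot other than the figure-eight, both the number and the genus of these surfaces are bounded by a fixed polynomial in the crossing number.
\end{abstract}

\maketitle

\section{Introduction}

How many surfaces does a hyperbolic 3-manifold contain? In a fixed manifold, one can ask how the count grows with the genus, as Kahn and Markovic \cite{KM} did for immersed surfaces and Dunfield, Garoufalidis and Rubinstein \cite{DGR} did for embedded ones. One can also ask for a single bound, in terms of volume, that holds in every manifold. Lackenby and Tsvietkova \cite{LT} recently found one: there are at most $(C\,\vol(M))^{C|\chi|}$ embedded essential surfaces with Euler characteristic at least $\chi$.

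For totally geodesic surfaces, one may hope to drop both the embeddedness and the restriction on Euler characteristic. An arithmetic manifold can contain infinitely many of them. But a non-arithmetic manifold contains only finitely many, by a theorem of Bader, Fisher, Miller and Stover \cite{BFMS}, proved independently for closed 3-manifolds by Margulis and Mohammadi \cite{MM}. This answered a question of Reid and McMullen. Both proofs pass to a limit along an infinite sequence of surfaces, and give no bound. We show that in the cusped case there is a bound that is universal and polynomial.

By a \emph{totally geodesic surface} in $M=\Gamma\backslash\HH^3$ we mean the quotient $S$ of a plane in $\HH^3$ by its stabiliser in $\Gamma$, provided this has finite area. Planes in the same $\Gamma$-orbit give the same surface. It may be closed or cusped, need not be embedded or orientable, and has area $2\pi|\chi(S)|$.

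\begin{theorem}\label{Thm:Main}
There is a universal constant $c_1$ such that, in every non-arithmetic orientable cusped hyperbolic 3-manifold $M$ of finite volume,
\[ \sum_S \mathrm{area}(S)\le \vol(M)^{c_1}, \]
where the sum runs over all totally geodesic surfaces. In particular, there are at most $\vol(M)^{c_1}$ such surfaces, and each satisfies $|\chi(S)|\le \vol(M)^{c_1}$.
\end{theorem}

The form of this bound cannot be improved. Passing to a finite cover multiplies both the sum and the volume by the degree, and there are non-arithmetic cusped manifolds in which the sum is positive \cite{LP}. So $c_1\ge1$. We make no attempt to compute $c_1$.

\begin{corollary}\label{Cor:Links}
There is a universal constant $c_2$ such that the following holds for every non-arithmetic hyperbolic link in $S^3$, and in particular for every hyperbolic knot other than the figure-eight. If the link has crossing number $n$, then the totally geodesic surfaces in its complement satisfy $\sum_S|\chi(S)|\le n^{c_2}$.
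\end{corollary}

Both results are proved in Section \ref{Sec:Conclusion}. The proof uses a cusp in an essential way, and we do not obtain a polynomial bound for closed manifolds.

\subsection{Related work}

Finiteness was first proved for hybrids, which are glued from pieces of incommensurable arithmetic manifolds, by Fisher, Lafont, Miller and Stover \cite{FLMS}; see also \cite{BO}. The closest published result to ours is due to Lindenstrauss and Mohammadi \cite{LM}. For a hybrid glued along a surface $\Sigma$, they bound the number of totally geodesic surfaces by
\[ L\big(\mathrm{area}(\Sigma)\,\vol(M)\,\eta_M^{-1}\kappa_M^{-1}\big)^{L/\kappa_M^4}. \]
Here $L$ is universal, $\eta_M$ is an injectivity radius and $\kappa_M$ is the rate of mixing of $M$, which can be arbitrarily small. Theorem \ref{Thm:Main} assumes no hybrid structure, and its exponent does not depend on $M$. Exact counts are known in some families, such as many twist knots \cite{LP}. For complex submanifolds of non-arithmetic ball quotients, where Hodge theory is available, Hu and Zhang \cite{HZ} have recently given a bound that is linear in the volume.

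We use neither Ratner's theorems nor superrigidity, but we do borrow several ideas. The Margulis function in Lemma \ref{Lem:Dimension} comes from \cite{EMM,MO,LM}. The use of Wolff's work on families of circles \cite{Wolff} to study geodesic planes is due to \cite{LM}; we use it in the form of the local smoothing theorem of Guth, Wang and Zhang \cite{GWZ}. Identifying the field of definition of a plane from part of its stabiliser is a step in \cite{FLMS,BO}. The descent on subspaces in Lemma \ref{Lem:LargePrimes} goes back to Furstenberg \cite{Fur}.

\section{Overview of the proof}

Let $M=\Gamma\backslash\HH^3$ be cusped, with volume $V$. Suppose that it contains finitely many totally geodesic surfaces whose total area $A$ exceeds $V^{c_1}$. We will show that $\Gamma$ is defined over an imaginary quadratic field and has integral traces, so that it is arithmetic. The difficulty is that surfaces of area $A$ carry usable information only along paths of length about $\log A$, whereas the loops needed to generate $\Gamma$ may have length about $V$. So we first treat the loops of length $O(\log V)$ at one basepoint, and then move the basepoint.

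Section \ref{Sec:Volume} shows that there are many loops of length $O(\log V)$, and that most geodesics of this length can be followed by a bounded number of such loops.

Section \ref{Sec:Area} shows that the surfaces are equidistributed at polynomially small scales. It also shows something stronger. Suppose that the planes are given labels, and that few labels can be told apart from any one distant viewpoint. Then the planes with a given label are themselves locally equidistributed.

In Sections \ref{Sec:Circles} and \ref{Sec:Cusp} we look at the planes that go deep into the cusp. Each such excursion is described by a large circle, whose radius is an algebraic number. We move randomly from one excursion to another on the same plane. This move is reversible, so for each absolute value, the curvature of the circle fails to increase at least half of the time. When a short loop is large for that absolute value, this forces points of the cusp lattice to lie close to a conic. That is impossible, unless the absolute value is essentially the usual one. It follows that the short loops near the cusp are defined over an imaginary quadratic field, with small denominators.

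In Sections \ref{Sec:Field} and \ref{Sec:Integral} we spread these conclusions through $M$. For integrality, the label of a plane is its equation modulo a prime power. The distribution of labels is nearly the same at all basepoints, and this prevents $\Gamma$ from translating along a Bruhat--Tits tree.

\section{Consequences of bounded volume}\label{Sec:Volume}

\subsection{Notation}
We keep $M$, $\Gamma$, $V$ and $A>V^{c_1}$ as above, and let $\calP$ be the set of planes in $\HH^3$ that cover the given surfaces. By \cite{CM}, $V>2$, so constants can be absorbed into powers of $V$.

The letters $C$ and $\kappa$ denote large and small positive universal constants, which may change from line to line. There are three further universal constants $K$, $N$ and $c_1$. They are chosen in this order, each sufficiently large in terms of the earlier ones, and $C$ and $\kappa$ never depend on them. We set
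\[ \rho=N\log V,\qquad \epsilon=e^{-\rho/(1000K)}. \]

A point of $\HH^3$ is \emph{thick} if every non-trivial element of $\Gamma$ moves it at least $0.1$. This is a Margulis constant \cite{Mey}, and the set of thick points is connected. The \emph{depth} of a point is its distance from this set. For thick $y$, write
\[ \Sigma_R(y)=\{\gamma\in\Gamma: d(y,\gamma y)\le R\}. \]
By packing, a ball of radius $R$ contains at most $Ce^{2R}$ points of $\Gamma y$, and at most $Ce^R$ of these lie within distance $1$ of a given plane. Zariski density always refers to $\PSL_2(\CC)$ as a real algebraic group.

\subsection{Short loops}

\begin{lemma}\label{Lem:Loops}
Let $y$ be thick and $R\ge1$.
\begin{enumerate}
\item $|\Sigma_R(y)|\ge\kappa e^{2R}/V^2$.
\item A subgroup of $\Gamma$ that is not Zariski dense contains at most $CRe^R$ elements of $\Sigma_R(y)$.
\end{enumerate}
Hence $\Sigma_r(y)$ generates a Zariski dense subgroup, for some $r=C\log V$ that we now fix.
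\end{lemma}

\begin{proof}
The function $z\mapsto|\Gamma y\cap B(z,R/2)|$ on $M$ has integral at least $\kappa e^R$. Two balls of radius $R/2$ with centres $d$ apart overlap in volume at most $Ce^{R-d}$. So the Cauchy--Schwarz inequality gives
\[ \sum_{\gamma\in\Sigma_R(y)}e^{-d(y,\gamma y)}\ge\kappa e^R/V. \]
The terms with $d(y,\gamma y)\le R-\log(CV)$ contribute less than half of this. This proves (1).

A subgroup $\Gamma'$ as in (2) is elementary or preserves a plane. So the spectrum of $\Gamma'\backslash\HH^3$ lies in $[1,\infty)$, by \cite{Sul}. Integration over balls of radius $R+1$ therefore has norm at most $CRe^R$ on $L^2(\Gamma'\backslash\HH^3)$. Testing this on the indicator function of $B(y,0.05)$ proves (2).
\end{proof}

\begin{lemma}\label{Lem:Good}
For each thick $y$ there is a set of \emph{bad} directions at $y$ with the following properties. It is a union of discs of visual radius $e^{-K\rho}$, and the concentric discs of twice this radius cover visual measure at most $\epsilon$. In every other direction, the geodesic segment of length $K\rho$ from $y$ stays within $\rho/10$ of $\Gamma y$.
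\end{lemma}

\begin{proof}
Let $B$ be the image of $B(y,0.05)$ in $M$, and let $\Omega$ be the set of points at distance at least $D$ from $B$. The Davies--Gaffney inequality \cite{Dav} gives
\[ \langle e^{-s\Delta}1_B,1_\Omega\rangle\le C\sqrt V e^{-D^2/4s}. \]
For $t\ge1$, the heat kernel of $\HH^3$ at time $t/2$ has radial density at least $\kappa/\sqrt t$ on $[t,t+1]$. So at most a proportion $C\sqrt{tV}e^{-D^2/2t}$ of the sphere of radius $t$ about $y$ is further than $D+3$ from $\Gamma y$. Take $D=\rho/20$ and sum over the integers $t\le K\rho$. Segments whose directions differ by at most $2e^{-K\rho}$ stay a bounded distance apart, and the lemma follows when $N$ is large.
\end{proof}

The remaining directions are called \emph{good}. Note that if $\gamma y$ lies within $\rho/2$ of an initial segment of length $R\le K\rho$ in a good direction, then $\gamma$ is a word of length at most $C(1+R/\rho)$ in $\Sigma_\rho(y)$.

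\subsection{The thin part}

\begin{lemma}\label{Lem:Thin}
The part of the surfaces at depth more than $D$ has area at most $Ae^{-D}$. At most $CAe^{4D}$ planes of $\calP$ meet a ball of radius $D$ about a thick point.
\end{lemma}

\begin{proof}
Let $a(D)$ be the area in question. Each component of this part of a surface embeds in the quotient of $\HH^2$ by an elementary group, where boundary length is at least area. The coarea formula gives $a'\le-a$. For the second statement, each such plane has area at least $\pi$ in the concentric ball of radius $D+1$, and this ball maps to $M$ with multiplicity at most $Ce^{4D}$.
\end{proof}

\section{Consequences of large area}\label{Sec:Area}

\subsection{Frames and circles}
Let $G=\PSL_2(\CC)$, $H=\PSL_2(\RR)$ and $X=\Gamma\backslash G$, with Haar measure of total mass $V$. Put
\[ u_w(\zeta)=\zeta+w,\qquad a_s(\zeta)=e^s\zeta,\qquad m_\theta(\zeta)=ie^{i\theta}\zeta. \]
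We view $x\in G$ as a frame. It has a basepoint, a forward endpoint $x\infty$, and a plane $P_x$ bounded by $x(\RR\cup\infty)$. The frames with $P_x\in\calP$ form finitely many closed $H$-orbits in $X$. Let $\mu$ be the $H$-invariant probability measure on them given by area. For $Z\subset\calP$, let $\mu_Z$ be the lift of $V\mu$ to $G$, restricted to the frames with $P_x\in Z$. The norm $\|\chi\|$ of a smooth function is its $C^k$ norm with respect to left-invariant vector fields, for a large fixed $k$.

Describe a circle in $\CC$ by its centre $z$ and radius $t$, and let $\calD=\{|z|\le2,\ 1/2\le t\le3\}$. For $b\in G$, let $\nu_b$ give mass $1/A$ to each $P\in\calP$ for which the boundary of $b^{-1}P$ lies in $\calD$. We also view $\nu_b$ as a measure on $\calD$. Its total mass is at most $Ce^{4\,\dep(b)}$. For such a plane and $\delta=e^{-R}\le1$, set
\[ x_R(b,P,\theta)=b\,u_{z+te^{i\theta}}\,m_\theta\, v_t\,a_{-R},\qquad\text{where } v_t(\zeta)=\frac{\zeta}{1-i\zeta/2t}. \]
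This frame has plane $P$. It is within $C\delta$ of $b\,u_{z+te^{i\theta}}m_\theta a_{-R}$, and the basepoint of $x_Ra_R$ is within distance $5$ of that of $b$. Writing $\EE_\theta$ for the average over $\theta$, we have
\begin{equation}\label{Eq:Unfold}
\mu_Z(\chi)=C_{\calD}\,V\int_G\int_Z\EE_\theta\,\chi(x_R(b,P,\theta))\,d\nu_b(P)\,db .
\end{equation}
Indeed, for a single plane, both sides are measures on its frames that are invariant under its stabiliser in $G$. For a function on $X$, the same formula, with $\int_X$ in place of $V\int_G$, computes $\mu(\chi)$. The formula also holds for any smaller box in place of $\calD$.

The local smoothing theorem \cite{GWZ} states that
\[ \|e^{it\sqrt{-\Delta}}f\|_{L^4(\RR^2\times[1,2])}\le C_\varepsilon\lambda^\varepsilon\|f\|_{L^4(\RR^2)} \]
for all $\varepsilon>0$, whenever the frequencies of $f$ are at most $\lambda$ and $\lambda\ge1$. We need the following consequence. We say that a function has \emph{frequency $\lambda$} if its Fourier support lies in $\{\lambda/2\le|\cdot|\le2\lambda\}$, or in $\{|\cdot|\le2\}$ when $\lambda=1$.

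\begin{lemma}\label{Lem:Smoothing}
Let $\nu$ be a measure on $\calD$ of mass at most $m$ that gives mass at most $m\lambda^{-\alpha}$ to each ball of radius $1/\lambda$. If $f(\zeta,\theta)$ has frequency $\lambda$ in $\zeta\in\CC$, then
\[ \int\big|\EE_\theta f(z+te^{i\theta},\theta)\big|\,d\nu\le C_\varepsilon\, m\,\lambda^{(1-\alpha)/4+\varepsilon}\max_{j\le C}\sup_\theta\|\partial_\theta^jf(\cdot,\theta)\|_{L^4}. \]
\end{lemma}

\begin{proof}
Expand $f$ as a Fourier series in $\theta$. By stationary phase, the circular average with weight $e^{in\theta}$ is a sum of the two operators $e^{\pm it\sqrt{-\Delta}}$ composed with symbols of order $-1/2$, whose bounds are polynomial in $n$. So the average has $L^4$ norm at most $C_\varepsilon\lambda^{-1/2+\varepsilon}$ times the stated norm of $f$, over $1/4\le t\le4$. Its frequencies in $(z,t)$ are at most $4\lambda$. We may therefore smooth $\nu$ at scale $1/\lambda$ by a rapidly decaying kernel, whose tail outside this range of $t$ is negligible. The smoothed density has $L^1$ norm at most $Cm$ and $L^\infty$ norm at most $Cm\lambda^{3-\alpha}$. So its $L^{4/3}$ norm is at most $Cm\lambda^{(3-\alpha)/4}$, and H\"older's inequality applies.
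\end{proof}

This gives a saving once $\alpha>1$, so we next show that the planes have dimension more than $1$. Let $\mathfrak r=i\,\mathfrak{sl}_2(\RR)$, and let $n(x,\delta)$ be the number of $w\in\mathfrak r$ with $|w|\le\delta$ and $P_{x\exp w}\in\calP$. This counts the planes that are $\delta$-close to $P_x$ at $x$.

\begin{lemma}\label{Lem:Dimension}
If $A^{-1/3}\le\delta\le V^{-C}$, then $\mu\{x:n(x,\delta)>A\delta^{3/2}\}\le\delta^\kappa$.
\end{lemma}

\begin{proof}
Fix $\varepsilon=10^{-3}$, and for now let $1/A\le\delta=e^{-R}\le V^{-C}$.

\textbf{Step 1.} Let $f(x)=\sum|w|^{\varepsilon-1}$, summed over the non-zero vectors counted by $n(x,\kappa)$. By \cite[Lemma 5.1]{EMM}, there is $s$ such that averaging $|w|^{\varepsilon-1}$ over the adjoint action of $a_{-s}\mathrm{SO}(2)$ decreases it by a factor of at least $2$. Let $\mathsf A$ denote averaging over $x\,\mathrm{SO}(2)a_s$. Lemma \ref{Lem:Thin} bounds the number of vectors that newly enter the sum, and so $\mathsf Af\le f/2+CAe^{4\,\dep}$. By concavity,
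\[ \mathsf A(f^{1/8})\le2^{-1/8}f^{1/8}+CA^{1/8}e^{\dep/2}. \]
The last term has integral at most $CA^{1/8}$, by Lemma \ref{Lem:Thin}. Iterating, and using the invariance of $\mu$, we get for all $j$ and $L$
\[ \mu(\min(f^{1/8},L))\le\mu(\min(2^{-j/8}f^{1/8},L))+CA^{1/8}. \]
Hence $\mu(f^{1/8})\le CA^{1/8}$. So outside a set of measure $C\delta^{\varepsilon/8}$, both $f/A$ and $e^{4\,\dep}$ are at most $\delta^{-\varepsilon}$. By \eqref{Eq:Unfold}, we can write $\nu_b=\nu_b'+\nu_b''$, where $\int_X\nu_b''(\calD)\,db\le C\delta^{\varepsilon/8}$, and $\nu'_b$ gives mass at most $C\delta^{-2\varepsilon}\ell$ to each ball of radius $\ell\ge\delta$.

\textbf{Step 2.} Let $g'(\zeta)$ be $\delta^{-1}$ times the $\nu_b'$-mass of the circles passing within $\delta$ of $\zeta$. Define $g''$ likewise, and put $g=g'+g''$. Given $\Omega\subset\CC$, convolve $1_\Omega$ with a non-negative band-limited bump at scale $\delta$, and apply Lemma \ref{Lem:Smoothing} with $\alpha=1$ to each dyadic frequency. This gives $\int_\Omega g'\le\delta^{-4\varepsilon}|\Omega|^{1/4}$. The set $\Omega=\{g'>\delta^{-1/5}\}$ has area at most $C\delta^{1/5-2\varepsilon}$. Therefore
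\[ \int_X\int_{\{g>2\delta^{-1/5}\}}g\;\le\;2\int_X\Big(\int_\Omega g'+\int_\CC g''\Big)\;\le\;\delta^\kappa. \]
Now take $x=x_{R/2}(b,P,\theta)$, with $(z,t)$ in a box in the interior of $\calD$. The circles of all the planes counted by $n(x,\kappa\sqrt\delta)$ lie in $\calD$ and pass within $\delta/2$ of $z+te^{i\theta}$. If there are more than $2A\delta^{4/5}$ of them, then $g>2\delta^{-1/5}$ on the $\delta/2$-disc about this point. By the last display and \eqref{Eq:Unfold}, such $x$ have $\mu$-measure at most $C\delta^\kappa$. Renaming $\kappa\sqrt\delta$ as $\delta$ proves the lemma.
\end{proof}

\subsection{Equidistribution}
Suppose that partitions $\calQ_b$ of $\calP$ are given, depending measurably and $\Gamma$-equivariantly on $b\in G$. For given $Z\subset\calP$ and $R$, we call a frame $x$ \emph{resolved} if $Z$ is a union of parts of $\calQ_b$ whenever the basepoint of $b$ is within distance $5$ of that of $xa_R$.

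\begin{proposition}\label{Prop:Invariance}
There is $\kappa>0$ such that the following hold whenever $A^{-\kappa}\le\delta=e^{-R}\le V^{-1/\kappa}$ and $w\in\CC$ satisfies $|w|\le\delta^{-\kappa}$. For a smooth function $\chi$, put $\psi(x)=\chi(xu_w)-\chi(x)$.
\begin{enumerate}
\item If $\chi$ is defined on $X$, then $|\mu(\psi)|\le\delta^\kappa\|\chi\|$.
\item Suppose that $\chi$ is defined on $G$ and supported within distance $\kappa R$ of some thick point, and that each $\calQ_b$ has at most $\delta^{-\kappa}$ parts. Then
\[ |\mu_Z(\psi)|\le\delta^\kappa\|\chi\|+\int_{\mathrm{unresolved}}|\psi|\,d\mu_\calP. \]
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas \ref{Lem:Thin} and \ref{Lem:Dimension} and \eqref{Eq:Unfold}, we can write $\nu_b=\nu_b'+\nu_b''$ with the following properties. We have $\int_X\nu_b''(\calD)\,db\le\delta^{\kappa_0}$ for a universal $\kappa_0>0$. Also, $\nu_b'$ satisfies the hypothesis of Lemma \ref{Lem:Smoothing}, with $\alpha=3/2$ and $m=\delta^{-1/100}$, for every dyadic $\lambda\in[\delta^{-1/2},\delta^{-2}]$.

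Let $\chi$ be any smooth function on $G$. Let $E(\zeta,\theta)$ be $\chi(bu_\zeta m_\theta a_{-R})$, multiplied by a fixed cutoff that equals $1$ for $|\zeta|\le6$. For $|\zeta|\le5$,
\[ \psi(bu_\zeta m_\theta a_{-R})=E(\zeta+\delta ie^{i\theta}w,\theta)-E(\zeta,\theta). \]
The part of the right-hand side with frequency $\lambda$ is bounded by $C\lambda\delta|w|\,\|\chi\|$, since it is a difference. It is also bounded by $C(\lambda\delta)^{-1}\|\chi\|$, since $E$ is smooth at scale $\delta$. We use these bounds for $\lambda\notin[\delta^{-1/2},\delta^{-2}]$. For the other frequencies we use Lemma \ref{Lem:Smoothing}, noting that the $\theta$-derivatives are at most $\delta^{-C\kappa}\|\chi\|$. The result is
\begin{equation}\label{Eq:Saving}
\int\big|\EE_\theta\,\psi(x_R(b,P,\theta))\big|\,d\nu_b'(P)\le\delta^{1/25-C\kappa}\|\chi\|.
\end{equation}
With \eqref{Eq:Unfold}, this proves (1) for small $\kappa$.

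For (2), apply \eqref{Eq:Unfold} to $\psi$. Those $b$ for which $Z$ is not a union of parts of $\calQ_b$ produce only unresolved frames, and account for the last term. Fold the rest of the integral onto a fundamental domain for $\Gamma$. For each $b$ in this domain and each part of $\calQ_b$, the function $\chi$ is then replaced by a sum of some of its $\Gamma$-translates, which is the same for all planes in that part. This sum has norm at most $C\delta^{-4\kappa}\|\chi\|$. Apply \eqref{Eq:Saving} to it, add over the parts, and bound the contribution of $\nu_b''$ trivially. The total is at most $\delta^{\min(1/25,\kappa_0)-C\kappa}\|\chi\|$.
\end{proof}

\begin{corollary}\label{Cor:Equi}
Every smooth $\chi$ on $X$ satisfies $\big|\mu(\chi)-V^{-1}\int_X\chi\big|\le A^{-\kappa}\|\chi\|$.
\end{corollary}

\begin{proof}
Fix a smooth, compactly supported, bi-$\mathrm{SO}(3)$-invariant probability density $\varphi$ on $G$. Each element of its support is a bounded product of bounded elements of $H$ and bounded translations $u_w$. So $|(\mu*\varphi-\mu)(\chi)|\le\eta\|\chi\|$, where $\eta=A^{-\kappa}$. It follows that consecutive measures $\mu*\varphi^{*j}$, for $j\ge1$, differ by at most $C\eta$ in total variation. After discarding mass $\eta$ by Lemma \ref{Lem:Thin}, $\mu*\varphi$ is given by a function on $M$ that is bounded by $\eta^{-C}$. The spectral gap of $M$ is at least $\kappa/V^2$, by \cite{Dod}. So after $\eta^{-1/2}$ further convolutions, the measure is within $C\eta$ of uniform.
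\end{proof}

From now on, all test functions will be supported within distance $O(\rho)$ of a thick point and will have norm $e^{O(\rho)}$, with implied constants depending on $K$. Since $c_1$ is chosen last, we may therefore replace sums over $\calP$ by a constant times $A/V$ times integrals against the invariant measure $t^{-3}dz\,dt$. The error is less than $A$ times any prescribed power of $e^{-\rho}$. We refer to this as \emph{equidistribution}.

\section{Large circles in the cusp}\label{Sec:Circles}

\subsection{Normalisation and heights}
Place a cusp at $\infty$, with translation lattice $\calL=\ZZ+\ZZ\tau$, where $1,\tau$ is a reduced basis. Lift elements of $\Gamma$ to $\mathrm{SL}_2(\CC)$. Let $c(\gamma)$ be the lower left entry of $\gamma$, and let $|\gamma|$ be the largest modulus of an entry. By Shimizu's lemma, $|c(\gamma)|\ge1$ unless $\gamma$ fixes $\infty$. Hence $|\tau|\le CV$, and the point $o$ at height $2$ above $0$ is thick. By Lemma \ref{Lem:Loops}, after translating the coordinate, there is $\gamma_*\in\Gamma$ with $\gamma_*\infty=0$ and $|\gamma_*|\le V^C$. Put $c_*=c(\gamma_*)$.

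The entries of $\Gamma$ are now algebraic \cite[Chapter 3]{MR}. So are the equations of the planes of $\calP$, since their circles pass through fixed points of elements of $\Gamma$. Choose a Galois number field $k\subset\CC$ containing all these entries, and the centre $z(P)$ and radius $t(P)$ of each of these circles that is not a line. This is possible since $\calP/\Gamma$ is finite. Put
\[ f_P(\zeta)=(\zeta-z(P))(\bar\zeta-\overline{z(P)})-t(P)^2. \]

For each place $v$ of $k$, let $|\cdot|_v$ extend a standard absolute value on $\QQ$. We write $\int dv$ for the sum over places with weights $[k_v:\QQ_v]/[k:\QQ]$. The archimedean places have total weight $1$. The height of $\alpha\ne0$ is
\[ h(\alpha)=\int\log^+|\alpha|_v\,dv=\int\log^+|\alpha|_v^{-1}\,dv, \]
the equality being the product formula. Let $\|\gamma\|_v$ be the maximum of $1$ and the absolute values of the entries of $\gamma$, and let $h(\gamma)=\int\log\|\gamma\|_v\,dv$. Put $J=10^6$ and
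\[ E_v=\log^+\max\big\{|\tau|_v,\ |\bar\tau|_v,\ |\tau-\bar\tau|_v^{-1},\ |c_*|_v^{-1},\ |\bar c_*|_v^{-1},\ |J!|_v^{\pm1}\big\},\qquad h_0=\int E_v\,dv. \]
We write $a\lesssim_v b$ if $a\le e^{CE_v}b$.

\begin{lemma}\label{Lem:Grid}
Let $f$ be a polynomial over $k$ in at most eight variables, of degree at most two in each. Let $\|f\|_v$ be the largest absolute value of a coefficient. Then $|f|_v\gtrsim_v\|f\|_v$ at all but a proportion $16/J$ of the points with coordinates in $\{1,\dots,J\}$. If $v$ is finite, then the lower bound can be taken to be $|J!|_v^{16}\|f\|_v$, and the statement holds on every integer translate of this box.
\end{lemma}

\begin{proof}
In one variable, Lagrange interpolation shows that there are at most two exceptions. Now induct on the number of variables. For finite $v$, integer translations preserve $\|f\|_v$.
\end{proof}

\subsection{A reversible move between circles}
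The construction has the following data: a large number $W\ge V$, a positive integer $q\le W$, and at most ten elements of $\Gamma$, called \emph{types}, each with $|w|\le W$. We will always have $W\le e^{C\rho}$. Put $Q=W^C$ for a sufficiently large $C$, and $T=Q^4$.

Choose types $w,w'$, integers $j,j'\in\{1,\dots,J\}$ and $\gamma_0\in\Sigma_{\log Q}(o)$, uniformly and independently. Form
\[ \gamma_1=w\,u_j\,\gamma_0\,u_{-j'}\,w'^{-1}. \]
Then $|\gamma_1|^2\le W^CQ$. By Lemma \ref{Lem:Loops}, each value of $\gamma_1$ has probability at most $W^CQ^{-2}$. (Here and in the next proof, the exponents of $W$ do not depend on the choice of $Q$.) We condition on $c(\gamma_1)\ne0$, which fails with probability at most $W^C/Q$.

Fix a non-zero, even, smooth function $\beta\ge0$ supported in $\{1/2\le|s|\le1\}$. Choose $P_1\in\calP$ with probability proportional to
\[ \beta\big(T/t(P_1)\big)\,\beta\big(T/t(\gamma_1^{-1}P_1)\big). \]
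Finally, put $P=u_nP_1$ and $\gamma=u_n\gamma_1u_{n'}$. Here $n,n'\in\calL$ are uniform among those for which the centres of $P$ and $\gamma^{-1}P$ lie in the fundamental parallelogram of $q\calL$.

We call $(P,\gamma)$ a \emph{random edge at $P$}. It has \emph{type} $w$, \emph{lattice point} $n$, \emph{endpoint} $\xi=\gamma\infty$ and \emph{angle} $\arg(\xi-z(P))$. The endpoint lies within $C/T$ of the circle of $P$, because
\begin{equation}\label{Eq:Radius}
t(P)/t(\gamma^{-1}P)=\pm\,c(\gamma)\overline{c(\gamma)}\,f_P(\xi).
\end{equation}
The law of a random edge is invariant under the \emph{reversal} $(P,\gamma)\mapsto(\gamma^{-1}P,\gamma^{-1})$. It does not depend on any choice of place.

\begin{lemma}\label{Lem:Uniform}
Divide the circle of angles into $\lceil W\rceil$ equal sectors. With probability at least $1-1/W$, the plane $P$ has the following property. Conditionally on $P$, the joint law of the type, the sector, and $n$ modulo $q\calL$ is within $1/W$ of uniform in total variation.
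\end{lemma}

\begin{proof}
Fix a type, a residue class $n_0+q\calL$, and a smooth function $\phi$ of the angle, with mean $\bar\phi$ and derivatives bounded by powers of $W$. Write $c=c(\gamma_1)$ and $\xi_1=\gamma_1\infty$. Put
\[ g(\zeta)=\frac{T|c|^2}{\pi t\int\beta}\ \beta\Big(\frac{T|c|^2(|\zeta|^2-t^2)}{t}\Big)\,\phi(\arg\zeta),\qquad
Y(z,t)=q^2\,\mathrm{Im}(\tau)\sum_{n\in n_0+q\calL}g(\xi_1+n-z). \]
Then $Y$ has mean $\bar\phi$ over $z\in\CC/q\calL$. Let $\EE Y$ be its expectation over $\gamma_1$ of the given type. By equidistribution, the total weight in the choice of $P_1$ is proportional to $|c|^{-2}$, up to negligible error. So, by \eqref{Eq:Radius}, the $\phi$-weighted probability of the given type and residue together with a given $P$ is proportional to $t\beta(T/t)\,\EE Y(z,t)$. It therefore suffices to show that $\EE Y$ has variance at most $Q^{-1/2}$. By equidistribution, we may compute this with $z$ uniform and with $t$ smoothly distributed in $[T,2T]$.

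Take two independent copies $\gamma_1,\gamma_1'$. The mean of $YY'$ over $z$ is
\[ q^2\,\mathrm{Im}(\tau)\sum_{n\in q\calL}g^*(\xi_1-\xi_1'+n),\qquad\text{where } g^*(\zeta)=\int g(\zeta+\zeta')g'(\zeta')\,d\zeta'. \]
This is a Riemann sum for $\int g^*=\bar\phi^2$. The functions $g$ and $g'$ live on annuli of radius $t$ and widths about $1/(T|c|^2)$ and $1/(T|c'|^2)$. The convolution of two uniform measures on circles of radius $t$ has density a constant times $|\zeta|^{-1}(4t^2-|\zeta|^2)^{-1/2}$. Where $\sqrt T\le|\zeta|\le2t-\sqrt T$, the gradient of $g^*$ is at most $W^CT^{-1/2}$ times this density. The range $|\zeta|\ge2t-\sqrt T$ contributes at most $W^CT^{-1/4}$ after averaging over $t$. For $|\zeta|\le\sqrt T$ we have
\[ |g^*(\zeta)|\le W^C\min\{|c|^2,\ 1/(T|\zeta|)\}. \]
Two distinct points $\xi_1+n$ and $\xi_1'$ are at least $1/|cc'|$ apart. Altogether, the variance is at most
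\[ W^C\Big(T^{-1/4}+Q/T+\EE\big[\,|c|^2;\ \xi_1\equiv\xi_1'\bmod\calL\,\big]\Big). \]

The congruence means that $\gamma_1$ and $\gamma_1'$ lie in the same double coset of $\calL$. An element of this double coset with diagonal entries $a,d$ is determined by $a/c$ and $d/c$, which range over cosets of $\calL$. If its entries are at most $L$, then $(1+|a/c|)(1+|d/c|)\le CL/|c|$. So there are at most $CL^2|c|^{-2}\log L$ such elements. The last expectation is therefore at most $W^CQ^{-1}\log Q$, as required.
\end{proof}

Suppose that no type fixes $\infty$. We call an edge \emph{regular at $v$} if
\begin{equation}\label{Eq:Regular}
|c(\gamma)|_v\gtrsim_v|c(w)c(w')|_v,\qquad|\xi-n-w\infty|_v\lesssim_v|c(w)|_v^{-2},
\end{equation}
and the same inequalities hold for the complex conjugates of these numbers.

\begin{lemma}\label{Lem:Regular}
For each $v$, a random edge is regular at $v$ with probability at least $0.99$.
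\end{lemma}

\begin{proof}
The entry $c(\gamma)$ is affine in each of $j$ and $j'$, and its $2\times2$ matrix of coefficients has determinant $\pm c(w)^2c(w')^2$. Also $\xi-n-w\infty$ is either zero or $-c(w)^{-2}(j+\zeta)^{-1}$, where $\zeta$ does not depend on $j$. Now apply Lemma \ref{Lem:Grid}.
\end{proof}

By \emph{$l$ edges at a common plane}, we mean a random $P$ together with $l$ conditionally independent edges at $P$. If one edge has some property with probability at least $0.4$, then by convexity all $l$ have it with probability at least $0.4^l$.

\section{Short loops near the cusp}\label{Sec:Cusp}

Let $D(\zeta_1,\dots,\zeta_4)$ be the determinant with rows $(1,\zeta_i,\bar\zeta_i,\zeta_i\bar\zeta_i)$. It vanishes exactly when the four points lie on a circle or line. It is unchanged by a common translation, and by replacing the last column with $f_P(\zeta_i)$.

\subsection{Bounding the heights}
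For $w\in\Gamma$, let $w^\sharp=\gamma_*^{-1}u_jwu_{j'}\gamma_*$, with $j,j'$ uniform in $\{1,\dots,J\}$. As a polynomial in $j$ and $j'$, the entry $c(w^\sharp)$ has coefficients $\pm c_*^2$ times the entries of $w$. So for each $v$, with probability at least $0.99$,
\begin{equation}\label{Eq:Sharp}
|c(w^\sharp)|_v\gtrsim_v\|w\|_v\quad\text{and}\quad|\overline{c(w^\sharp)}|_v\gtrsim_v\|\bar w\|_v.
\end{equation}

Given $w\in\Gamma$ and $q$, with $|w|,q,V\le W$, perform the following experiment. In each of its two rounds, $W$ is replaced by a suitable fixed power of itself.
\begin{enumerate}
\item With $w^\sharp$ as the only type, take two edges at a common plane. Let $\Delta_1$ be the difference of their lattice points. Pick one of the two at random, and call its group element $\gamma$.
\item With $\gamma^\sharp$ as the only type, take four edges at a common plane. Let $\Delta_2$ be the value of $D$ on their lattice points.
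\end{enumerate}

\begin{proposition}\label{Prop:Small}
Let $s=\log\|w\|_v$. Suppose that $s>CE_v$ and, if $v$ is archimedean, that $s>C\log W$. Then
\[ \min(|\Delta_1|_v,|\Delta_2|_v)\le e^{-s/2} \]
with probability at least $10^{-3}$.
\end{proposition}

\begin{proof}
For a circle $P$ with centre $z$ and radius $t$, consider the bilinear form
\[ B_P\big((x,y),(x',y')\big)=\big((x-zy)(x'-\bar zy')-t^2yy'\big)/t. \]
It satisfies $B_{\gamma^{-1}P}(e,e')=\pm B_P(\gamma e,\bar\gamma e')$. Let $F(P)$ be the $v$-adic norm of the linear form $B_P((1,0),\cdot)$. By reversal, $F(\gamma^{-1}P)\le F(P)$ with probability at least $1/2$. For such an edge,
\[ \|B_P((\xi,1),\cdot)\|_v\lesssim_v F(P)\,\|\bar\gamma\|_v/|c(\gamma)|_v. \]
With probability at least $0.99\cdot0.4^2$, inequality \eqref{Eq:Sharp} holds and both edges of the first round are regular and of this kind. Subtracting their linear forms, we find that one of them satisfies
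\[ |\xi_1-\xi_2|_v\lesssim_v\|\bar\gamma\|_v/|c(\gamma)|_v. \]
By \eqref{Eq:Regular}, $|c(\gamma)|_v\gtrsim_ve^{2s}$ and $|\xi_1-\xi_2-\Delta_1|_v\lesssim_ve^{-2s}$. So either $|\Delta_1|_v\le e^{-s/2}$, or both $\|\gamma\|_v$ and $\|\bar\gamma\|_v$ are at least $e^s$.

In the latter case, this edge is picked and $\gamma^\sharp$ satisfies \eqref{Eq:Sharp} with probability at least $0.49$. Consider the second round. By reversal, the ratio \eqref{Eq:Radius} has absolute value at most $1$ at $v$ with probability at least $1/2$. With probability at least $0.4^4$, all four edges are regular and of this kind. Then $f_P(\xi_i)$, the difference $\xi_i-n_i-\gamma^\sharp\infty$, and its conjugate are all $\lesssim_ve^{-2s}$ in absolute value. The two invariance properties of $D$ now give $|\Delta_2|_v\lesssim_ve^{-2s}$, with an extra factor $W^C$ if $v$ is archimedean. The product of the three probabilities exceeds $10^{-3}$.
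\end{proof}

\begin{corollary}\label{Cor:Heights}
We have $h_0\le C\log V$. If $|w|\le W$ and $V\le W\le e^{C\rho}$, then $h(w)\le C\log W$.
\end{corollary}

\begin{proof}
Take $q=1$. We first check that $\Delta_1\Delta_2=0$ with probability less than $10^{-4}$. By Lemma \ref{Lem:Uniform}, for a typical plane no lattice point has conditional probability more than $C/W$, and three lattice points are collinear with probability at most $C/W$. Here $W$ is the parameter of the round in question. A circle contains at most $C_\varepsilon T^\varepsilon$ points of $\calL$ of modulus at most $CT$. Indeed, if it contains five, then in lattice coordinates it is an ellipse with integer coefficients of size $T^C$, and the divisor bound applies. Since $T$ is a fixed power of $W$, the claim follows.

So for every $v$,
\[ \log\|w\|_v\le CE_v+C\,1_{v|\infty}\log W+C\,\EE\big[\log^+|\Delta_1|_v^{-1}+\log^+|\Delta_2|_v^{-1};\ \Delta_1\Delta_2\ne0\big]. \]
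The law of the experiment does not depend on $v$, and $h(\Delta_i)\le C(\log W+h_0)$. Integrating over $v$ gives
\[ h(w)\le C(\log W+h_0). \]
The elements $u_1\gamma_*u_1\gamma_*^{-1}$ and $u_\tau\gamma_*u_1\gamma_*^{-1}$ have traces $2-c_*^2$ and $2-\tau c_*^2$. So one of them, $g$ say, satisfies $h_0\le C(1+h(\tr\,g))$. Now $h(g^l)\ge l\,h(\tr\,g)-Cl$ and $|g^l|\le V^{Cl}$. Taking $w=g^l$, for a large fixed $l$, gives $h_0\le C\log V$.
\end{proof}

\subsection{The field}

\begin{proposition}\label{Prop:CuspField}
The field $F=\QQ(\tau)$ is imaginary quadratic, and $\Sigma_\rho(o)\subset\PGL_2(F)$.
\end{proposition}

\begin{proof}
Let $g\in\Gamma$ satisfy $|g|\le e^{2\rho}$ and $c(g)\ne0$, and put $\omega=c(g)^{-2}$. We will show that $F$ is quadratic and contains $\omega$.

By Corollary \ref{Cor:Heights}, for $99\%$ of the embeddings $\sigma\colon k\to\CC$, the numbers $e^{E_\sigma}$, $|\sigma\omega|^{\pm1}$ and $|\sigma\bar\omega|^{\pm1}$ are at most $e^{C\rho}$. Fix such a $\sigma$. In this proof, $O(\cdot)$ hides factors $e^{C\rho}$. Let $m$ be an integer that is a much larger fixed power of $e^\rho$. Use $q=1$ and the ten types
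\[ w_l=g\,u_{lm}\,g^{-1}\quad(1\le l\le10),\qquad c(w_l)=-lm/\omega,\qquad w_l\infty=g\infty-\omega/(lm). \]
With probability at least $0.4$, an edge is regular both at $\sigma$ and at the identity embedding, and the ratio \eqref{Eq:Radius} has absolute value at most $1$ at $\sigma$. By Lemma \ref{Lem:Uniform}, there are a plane $P$ and two different types, each of which occurs in five such edges at $P$ whose angles are $\kappa$-separated. Write $z=z(P)$ and $t=t(P)$.

Put $\Phi(\zeta)=(\sigma\zeta,\sigma\bar\zeta)$ for $\zeta\in k$. Let $\Lambda=(\Lambda_1,\Lambda_2)\colon\CC\to\CC^2$ be the real-linear map that agrees with $\Phi$ on $\calL$. Consider one of our edges, with type $w_l$ and angle $\theta$. By \eqref{Eq:Regular},
\[ \Phi(\xi-z)=t\Lambda(e^{i\theta})+(x_l,y_l)+O(m^{-2}),\qquad\text{where }(x_l,y_l)=(\Phi-\Lambda)(w_l\infty-z). \]
The product of the two coordinates on the left is $\sigma(t^2)+\sigma f_P(\xi)$, and $\sigma f_P(\xi)=O(m^{-4})$. So the trigonometric polynomial
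\[ \big(t\Lambda_1(e^{i\theta})+x_l\big)\big(t\Lambda_2(e^{i\theta})+y_l\big)-\sigma(t^2) \]
is $O(m^{-2}(t+|x_l|+|y_l|))$ at five separated angles. It has degree two, so its coefficients satisfy the same bound.

Its first harmonic is $t(y_l\Lambda_1+x_l\Lambda_2)(e^{i\theta})$. Since $|\sigma(\tau-\bar\tau)|\ge e^{-C\rho}$, this gives $x_l,y_l=O(m^{-2})$. Subtracting the estimates for the two types yields
\[ \Phi(\omega)=\Lambda(\omega)+O(1/m). \]
Next write $\Lambda_i(\zeta)=a_i\zeta+b_i\bar\zeta$, where $a_i+b_i=1$. The second harmonic gives $a_1a_2=O(m^{-2})$ and $b_1b_2=O(m^{-2})$. So $\Lambda_1$ is within $O(m^{-2})$ of the identity or of complex conjugation. Hence $(\sigma\tau,\sigma\omega)$ is within $O(1/m)$ of $(\tau,\omega)$ or of $(\bar\tau,\bar\omega)$.

Let $\alpha$ be one of $\tau$, $\omega$ and $\tau+\omega$, and let $d$ be its degree. We have shown that $99\%$ of its conjugates lie within $m^{-1/2}$ of $\alpha$ or $\bar\alpha$. Suppose that one of these two discs contains $n$ conjugates. The discriminant of $\alpha$ is a non-zero integer, and so
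\[ n(n-1)\log(\sqrt m/2)\le d^2\big(2h(\alpha)+\log2\big)\le Cd^2\rho. \]
For one of the discs, $n\ge0.49d$. For large $m$ this forces $n=1$. So $\alpha$ is rational, or is quadratic with conjugate $\bar\alpha\ne\alpha$. Thus $F$ is imaginary quadratic, and both $\mathrm{Re}(\omega)$ and $\mathrm{Re}(\bar\tau\omega)$ are rational. Hence $\omega\in F$.

Finally, let $\gamma\in\Sigma_\rho(o)$ and let $\zeta$ be $\gamma\infty$, $\gamma0$ or $\gamma1$. Suppose that $\zeta\notin\{\infty,0,1\}$. These four points are images of $\infty$ under elements $g_i$ with $|g_i^{-1}g_j|\le e^{2\rho}$. Up to sign, the cross-ratios $\zeta$ and $1-\zeta$ are ratios of products of the numbers $c(g_i^{-1}g_j)$. So $\zeta^2$ and $(1-\zeta)^2$ lie in $F$, and hence so does $\zeta$. Therefore $\gamma\in\PGL_2(F)$.
\end{proof}

\subsection{The denominators}

\begin{proposition}\label{Prop:CuspDenominators}
For every $w\in\Sigma_\rho(o)$ and every finite place $v$, we have $\log\|w\|_v\le CE_v$.
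\end{proposition}

The point is that this bound does not grow with $\rho$.

\begin{proof}
Suppose that $\|w\|_v>1$, where $v$ lies over the prime $p$. Since $w\in\PGL_2(F)$, we have $h(w)\ge\kappa\log p$, and so $p\le e^{C\rho}$. Run the experiment with $q=p\,(J!)^{16}$.

Both $\Delta_1$ and $\Delta_2$ are polynomials, as in Lemma \ref{Lem:Grid}, in the integer coordinates of the lattice points. Their largest coefficients are $\gtrsim_v1$, since $D(0,1,2,\tau)=\pm2(\tau-\bar\tau)$. Whether $|f|_v\ge|J!|_v^{16}\|f\|_v$ holds at a point depends only on that point modulo $q$. So, by Lemmas \ref{Lem:Grid} and \ref{Lem:Uniform}, $|\Delta_1|_v$ and $|\Delta_2|_v$ are both $\gtrsim_v1$ with probability more than $1-10^{-4}$. Now compare with Proposition \ref{Prop:Small}.
\end{proof}

\section{Spreading the field through the manifold}\label{Sec:Field}

We identify a plane with its Hermitian form, up to scale, and so with a point of $\PP^3(\RR)$. The forms with entries in $F$ give a rational structure on this space, and we call the corresponding planes \emph{rational}.

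Let $y$ be thick. A plane $P\in\calP$ is \emph{good for $y$} if it meets $B(y,1)$ and at least half of its circle consists of good directions at $y$. Here the circle is measured from the point $y_P$ of $P$ nearest to $y$.

Fix an even bump function $\beta_0\colon\RR\to[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$. For thick points with $0.1\le d(y,y')\le2\rho$, a \emph{random plane through $y$ and $y'$} is a plane $P\in\calP$ chosen with probability proportional to
\begin{equation}\label{Eq:Weight}
\beta_0\big(e^\rho d(P,y)\big)\,\beta_0\big(e^\rho d(P,y')\big).
\end{equation}

\begin{lemma}\label{Lem:Through}
Each plane has probability at most $e^{5\rho}/A$, and each hyperplane of $\PP^3(\RR)$ has probability at most $0.01$. A uniform point on the circle of the random plane is bad for $y$ with probability at most $C\sqrt\epsilon$. In particular, the plane is good for both $y$ and $y'$ with probability at least $0.99$.
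\end{lemma}

\begin{proof}
By equidistribution, the total weight is at least $\kappa e^{-4\rho}A/V$, and the remaining statements may be checked for the invariant measure. The law is then invariant under rotation about the geodesic through $y$ and $y'$, and the plane makes an angle at most $Ce^{-\rho}$ with this geodesic at $y$. So the point on the circle is within $\sqrt\epsilon$ of an end of this geodesic with probability at most $C\sqrt\epsilon$, and elsewhere it has density at most $C/\sqrt\epsilon$.
\end{proof}

\begin{lemma}\label{Lem:Recurrence}
Let $E$ be a set of at least $\eta A$ planes that are good for $y$, and let $\rho\le R\le(K-1)\rho$. Then there are at least $\kappa\eta^4e^{2R}A$ pairs $(P,\gamma)$ such that $P\in E\cap\gamma E$, $\gamma\in\Sigma_{2R+2}(y)$, and $\gamma$ is a word of length at most $CR/\rho$ in $\Sigma_\rho(y)$.
\end{lemma}

\begin{proof}
For $P\in E$, let $D_P\subset P$ be the union of the segments of length $R$ from $y_P$ towards good points of its circle. It has area at least $\kappa e^R$. Project all these sets to the surfaces, which have total area $A$. By Cauchy--Schwarz,
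\[ \sum\mathrm{area}\big(D_P\cap\gamma D_{\gamma^{-1}P}\big)\ge\kappa\eta^2e^{2R}A, \]
where the sum is over pairs with $P\in E\cap\gamma E$. If a term is non-zero, then $\gamma$ has the required properties, by the remark after Lemma \ref{Lem:Good}. Each term is at most $Ce^{R-d/2}$, where $d=d(y,\gamma y)$. Since $|E|\le CA$, there are at most $CAe^s$ pairs with $d\le s$. So the pairs with $e^{d/2}\le\kappa\eta^2e^R$ contribute less than half of the sum. Each of the others contributes at most $C\eta^{-2}$.
\end{proof}

\begin{proposition}\label{Prop:Field}
$\Gamma\subset\PGL_2(F)$, and every plane of $\calP$ is rational.
\end{proposition}

\begin{proof}
A plane preserved by a non-elementary subgroup of $\PGL_2(F)$ is rational. Indeed, its form spans the fixed space of the commutator subgroup, which acts by rational matrices. So the second statement follows from the first.

Suppose that $y$ is thick and that $\Gamma_y=\langle\Sigma_\rho(y)\rangle$ lies in $\PGL_2(F)$. We claim that $\Sigma_{2\rho}(y)$ does too.

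Let $E$ be the set of irrational planes that are good for $y$, and write $|E|=\eta A$. Take $R=30\rho$. Consider the $\Gamma_y$-orbit of some $P_0\in E$. The stabiliser $\Delta$ of $P_0$ in $\Gamma_y$ is elementary. The planes of $E$ in this orbit correspond to points of $\Gamma_yy$ near $P_0$, modulo $\Delta$. Unit discs about the projections of these points cover $\Delta\backslash P_0$ with bounded multiplicity. The spectrum of $\Delta\backslash P_0$ lies in $[1/4,\infty)$, so integration over discs of radius $2R+6$ has norm at most $CRe^R$ on $L^2(\Delta\backslash P_0)$. Hence the number of pairs in Lemma \ref{Lem:Recurrence} is at most $CRe^R|E|$. It follows that $\eta\le e^{-6\rho}$.

Now let $1\ne\gamma\in\Sigma_{2\rho}(y)$, and let $P$ be a random plane through $y$ and $\gamma y$. By Lemma \ref{Lem:Through}, both $P$ and $\gamma^{-1}P$ are rational with probability at least $0.9$. By the same lemma, we can find five such planes in general position. So $\gamma$ acts on $\PP^3$ as a rational projective map. The rational forms of rank one correspond to the points of $\PP^1(F)$, and hence $\gamma\in\PGL_2(F)$. This proves the claim.

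Since $\Sigma_\rho(y')\subset\Sigma_{2\rho}(y)$ when $d(y,y')\le1$, Proposition \ref{Prop:CuspField} now gives $\Sigma_\rho(y)\subset\PGL_2(F)$ for every thick $y$. For any $\gamma\in\Gamma$, the points $\gamma\infty$, $\gamma0$ and $\gamma1$ are fixed by parabolics in $\Sigma_\rho(\gamma o)$. So they lie in $\PP^1(F)$, and $\gamma\in\PGL_2(F)$.
\end{proof}

\section{Spreading integrality through the manifold}\label{Sec:Integral}

\subsection{Trees}
For each prime $p$, take a completion of $F$ over $p$, and let $F_p$ be a ramified quadratic extension of it. Then $\PGL_2(F)$ acts without inversions on the Bruhat--Tits tree of $F_p$. Give each edge the length $-\log|\varpi|\ge\frac14\log p$, where $\varpi$ is a uniformiser. Let $\calT_p$ be the product of two copies of this tree, with the sum metric, and let $\gamma$ act on it by $(\gamma,\bar\gamma)$.

Each plane of $\calP$ gives a bilinear form $B$ on $F_p^2\times F_p^2$, up to scale. We call the resulting point $[B]\in\PP^3(F_p)$ its \emph{label}. A vertex $x$ of $\calT_p$ determines a norm on each copy of $F_p^2$, normalised to have determinant one. It therefore determines a norm $\|\cdot\|_x$ on bilinear forms, and an ultrametric $d_x$ on $\PP^3(F_p)$. Suppose that $d(x,x')=s$. Diagonalising the two norms simultaneously, we see that $d_x$ and $d_{x'}$ are $e^{2s}$-bi-Lipschitz, and that there is a hyperplane $\Pi$ with
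\begin{equation}\label{Eq:Norms}
\|B\|_{x'}\ge e^{s/2}\,d_x([B],\Pi)\,\|B\|_x\qquad\text{for all }B\ne0.
\end{equation}

\begin{definition}
A thick point $y$ is \emph{almost integral} if there are vertices $x_p(y)\in\calT_p$ such that
\[ \sum_p\ \max_{\gamma\in\Sigma_\rho(y)}d\big(x_p(y),\gamma x_p(y)\big)\le C_0\log V. \]
\end{definition}

By Corollary \ref{Cor:Heights} and Proposition \ref{Prop:CuspDenominators}, we can fix a universal $C_0$, independent of $K$ and $N$, for which $o$ is almost integral. The property is $\Gamma$-invariant, and we choose the vertices equivariantly.

\begin{lemma}\label{Lem:Span}
Let $y$ be almost integral. Suppose that $S\subset\Sigma_s(y)$ generates a Zariski dense subgroup and consists of words of length at most $m$ in $\Sigma_\rho(y)$. Then there are $1600$ words of length at most $C$ in $S^{\pm1}$ with the following property. For any sixteen of them, acting on forms, and for every $p$,
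\[ \big|\det\big(\tr(\gamma_i\gamma_j)\big)\big|_p\ge e^{-Cs}V^{-Cm}. \]
\end{lemma}

\begin{proof}
The action of $G$ on forms is absolutely irreducible, so $G$ spans the $16$-dimensional matrix algebra. As $G$ is an irreducible variety, it lies in no finite union of hyperplanes. A polynomial of bounded degree that vanishes on all words of a suitable bounded length vanishes on $\langle S\rangle$, since its translates span a space of bounded dimension. So we can choose the words one at a time, in such a way that any sixteen are linearly independent.

Each element acts as a rational matrix times the square root of a rational number. So each determinant is a non-zero rational number. It is at most $Ce^{Cs}$ in modulus, and its denominator is at most $V^{Cm}$.
\end{proof}

\subsection{Large primes}

\begin{lemma}\label{Lem:LargePrimes}
There is a universal $C_1$, independent of $K$ and $N$, such that the following holds. If $y$ is almost integral and $p>e^{C_1\rho}$, then $x_p(y)$ is the only vertex fixed by $\Sigma_r(y)$, and it is fixed by $\Sigma_{2\rho}(y)$.
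\end{lemma}

\begin{proof}
The edges of $\calT_p$ are longer than $C_0\log V$, so $\Sigma_\rho(y)$ fixes $x=x_p(y)$. It therefore acts on the reduction of the space of forms at $x$. For a set $S$ as in Lemma \ref{Lem:Span}, with $s\le C\rho$ and $m\le C$, the determinants are $p$-adic units. So $S$ acts irreducibly on this reduction. Taking $S=\Sigma_r(y)$ shows that there is no second fixed vertex.

Suppose that $\gamma\in\Sigma_{2\rho}(y)$ moves $x$. Consider a random plane through $y$ and $\gamma y$. After swapping the roles of these two points if necessary, its form satisfies $\|B\|_{\gamma x}\le\|B\|_x$ with probability at least $1/2$. By \eqref{Eq:Norms} and Lemma \ref{Lem:Through}, there is then a set $E$ of at least $\eta A$ planes, with $\eta=e^{-6\rho}$, that are good for $y$ and whose labels reduce into a proper subspace $U$.

Apply Lemma \ref{Lem:Recurrence} with $R=3\log(1/\eta)$. Let $S$ be the set of elements that occur in at least $\kappa\eta^4e^{-2R}A$ of the pairs. For small $\kappa$, these account for at least half of the pairs. By equidistribution, an element $g$ occurs in at most $CAe^{-d(y,gy)}$ pairs. If $\langle S\rangle$ were not Zariski dense, then by Lemma \ref{Lem:Loops} it would account for at most $CR^2A$ pairs, which is too few. So some $g\in S$ does not preserve $U$.

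We may now replace $E$, $U$ and $\eta$ by $E\cap gE$, $U\cap gU$ and $\eta^{11}$. After at most three such steps, $U$ is zero and $E$ is non-empty, which is absurd. Throughout, $R\le C\rho$, and this determines $C_1$.
\end{proof}

\subsection{Small primes}
In this subsection $p\le e^{C_1\rho}$, and we write $d_y$ and $\|\cdot\|_y$ for the metric and norm at $x_p(y)$. Let $\lambda_{y,y'}$ be the law of the label of a random plane through $y$ and $y'$. Let $\varphi_y$ be the radial density $\varphi$ from Corollary \ref{Cor:Equi}, centred at $y$. Let $\lambda_y$ be the law of the label of $P_x$, when $x$ is chosen according to $\varphi_y\mu_\calP$, normalised. Thus $\lambda_{\gamma y}=\gamma_*\lambda_y$, the push-forward of $\lambda_y$ under $\gamma$.

\begin{lemma}\label{Lem:Labels}
Let $y$ be almost integral, and let $y'$ be thick with $0.1\le d(y,y')\le2\rho$. If $Z$ is a union of $d_y$-balls of radius $e^{-\rho}$, then
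\[ |\lambda_{y,y'}(Z)-\lambda_y(Z)|\le\epsilon^\kappa. \]
\end{lemma}

\begin{proof}
We also write $Z$ for the set of planes with label in $Z$. We will apply Proposition \ref{Prop:Invariance}(2) with $R=(K-1)\rho$. For $b\in G$, choose equivariantly a point $\gamma y$ of the orbit nearest to $b$. Let $\calQ_b$ be the partition by $d_{\gamma y}$-balls of radius $e^{-2\rho}$. It has at most $e^{C\rho}$ parts, which is permitted since $K$ is large.

Suppose that $x$ is within $\rho/20$ of $y$ and that $x\infty$ is good for $y$. For $b$ near $xa_R$, the element $\gamma$ is then a word of length at most $CK$ in $\Sigma_\rho(y)$. So $d_y$ and $d_{\gamma y}$ differ by a factor at most $V^{CK}\le e^\rho$. Hence $x$ is resolved.

Let $\chi(x)$ be the weight \eqref{Eq:Weight} of $P_x$, multiplied by $\beta_0(e^\rho\ell)$, where $\ell$ is the distance from the basepoint of $x$ to $y_{P_x}$. Normalise it so that $\int_G\chi=1$. Then $\|\chi\|\le e^{C\rho}$, and $\mu_Z(\chi)$ equals $\lambda_{y,y'}(Z)$ up to negligible error. The frames in the support of $\chi$ are based within $2e^{-\rho}$ of $y$. So the average of $\chi(xg^{-1})$, over $g$ with law $\varphi$, is within $Ce^{-\rho}$ of $\varphi_y(x)$. It therefore suffices to show that right translation by $g$ changes $\mu_Z(\chi)$ by at most $\epsilon^\kappa$ on average.

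Write $g=u_a\,\iota\,u_{a'}\,\iota\,u_{a''}$, where $\iota(\zeta)=-1/\zeta$ lies in $H$. In these coordinates, Haar measure is a multiple of $|a'|^2\,da\,da'\,da''$. Outside an event of probability $\epsilon^\kappa$, all three coordinates are at most $\epsilon^{-1/100}$, and we discard that event. All partial products then keep the support within $\rho/20$ of $y$. Translation by $\iota$ preserves $\mu_Z$. By Proposition \ref{Prop:Invariance} and equidistribution, each of the three other translations costs at most $e^{-\rho}$, plus twice the probability that the forward endpoint at that stage lies in one of the doubled discs of Lemma \ref{Lem:Good}.

For $x$ with law $\chi$, these three endpoints are $x\infty$, $x(a)$ and $xg\infty$. The first lies in the doubled discs with probability at most $C\sqrt\epsilon$, as in Lemma \ref{Lem:Through}. For fixed $x$ and random $g$, the second has visual density at most $C\epsilon^{-1/10}$, and the third has bounded visual density. The lemma follows.
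\end{proof}

\begin{lemma}\label{Lem:Spread}
There is a universal $C_2$ such that, if $y$ is almost integral, then $\lambda_y$ gives mass at most $0.02$ to the $V^{-C_2}$-neighbourhood of any hyperplane, in the metric $d_y$.
\end{lemma}

\begin{proof}
Let $Z$ be this neighbourhood. Apply Lemma \ref{Lem:Span} to $\Sigma_r(y)$. The resulting elements $\gamma_i$ lie in $\Sigma_\rho(y)$. Applying Lemma \ref{Lem:Labels} at $y$ and at $\gamma_iy$ shows that $\lambda_y(Z)$ is within $2\epsilon^\kappa$ of $\lambda_y(\gamma_i^{-1}Z)$. Every matrix of norm one is a linear combination of any sixteen of the $\gamma_i$, with coefficients at most $V^C$. So for large $C_2$, no point lies in sixteen of the sets $\gamma_i^{-1}Z$. Hence $\lambda_y(Z)\le15/1600+2\epsilon^\kappa$.
\end{proof}

The next bound does not depend on the length of the chain.

\begin{lemma}\label{Lem:Chain}
Let $y_0,\dots,y_n$ be almost integral points with $0.1\le d(y_{i-1},y_i)\le2\rho$ and $n\le\epsilon^{-\kappa}$. Then $d(x_p(y_0),x_p(y_n))\le2C_2\log V$.
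\end{lemma}

\begin{proof}
Call a probability measure \emph{spread at $y$} if it gives mass less than $1/2$ to each neighbourhood in Lemma \ref{Lem:Spread}. Suppose that a measure is spread at both $y$ and $y'$, and let $s=d(x_p(y),x_p(y'))$. By \eqref{Eq:Norms}, some form $B$ has both $\|B\|_{y'}/\|B\|_y$ and its reciprocal at least $e^{s/2}V^{-C_2}$. So $s\le2C_2\log V$.

By Lemmas \ref{Lem:Labels} and \ref{Lem:Spread}, $\lambda_{y_{i-1},y_i}$ is spread at $y_{i-1}$ and at $y_i$. This gives the bound for consecutive points. Now suppose inductively that it holds between $y_0$ and each $y_j$ with $j<i$. Then the metrics $d_{y_0},\dots,d_{y_i}$ are all $V^C$-bi-Lipschitz to each other. Let $Z$ be a neighbourhood of a hyperplane as in Lemma \ref{Lem:Spread} at $y_i$. Then Lemma \ref{Lem:Labels} applies to $Z$ at each of these points, and so
\[ |\lambda_{y_0}(Z)-\lambda_{y_i}(Z)|\le0.01, \]
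provided the present $\kappa$ is less than half of the one there. So $\lambda_{y_0}$ is spread at $y_0$ and at $y_i$, which completes the induction.
\end{proof}

\section{Conclusion of the proof}\label{Sec:Conclusion}

\begin{lemma}\label{Lem:All}
Every thick point is almost integral.
\end{lemma}

\begin{proof}
Let $y$ be almost integral, and let $p\le e^{C_1\rho}$. Let $\gamma$ be a product of at most two elements of $\Sigma_{2\rho}(y)$. Applying Lemma \ref{Lem:Chain} to a chain in the orbit $\Gamma y$ shows that $\gamma^l$ moves $x_p(y)$ at most $2C_2\log V$, for all $l\le\epsilon^{-\kappa}/2$. A positive translation length in either tree is at least $\frac14\log2$. Also, $\epsilon^{-\kappa}$ exceeds any fixed power of $V$ when $N$ is large. So $\gamma$ is elliptic in both trees.

A finitely generated group acting on a tree without inversions has a fixed vertex if its generators and their pairwise products are elliptic \cite[I.6.5]{Ser}. Hence $\Sigma_{2\rho}(y)$ fixes a vertex of $\calT_p$. By Lemma \ref{Lem:LargePrimes}, the same is true for larger $p$. So every thick point within distance $1$ of $y$ is almost integral. Since $o$ is almost integral and the thick points form a connected set, the lemma follows.
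\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
If the inequality fails, then finitely many of the surfaces have total area $A>V^{c_1}$, and all of the above applies. We show that $\Gamma$ fixes a vertex of $\calT_p$ for every $p$.

Suppose first that $p>e^{C_1\rho}$. By Lemmas \ref{Lem:LargePrimes} and \ref{Lem:All}, the vertex $x_p(y)$ is a locally constant function of the thick point $y$. So it is constant, and by equivariance it is fixed by $\Gamma$.

Now suppose that $p\le e^{C_1\rho}$. A maximal $1$-separated set in the thick part of $M$ has at most $CV$ points. So $\Gamma$ is generated by finitely many elements $\gamma$ for which $o$ is joined to $\gamma o$ by a chain of at most $CV$ thick points, with steps between $0.1$ and $3$. Lemma \ref{Lem:Chain} shows, exactly as above, that these generators and their pairwise products are elliptic. So again there is a fixed vertex.

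Thus $\Gamma$ is a non-cocompact lattice in $\PGL_2(F)$, with $F$ imaginary quadratic, and it is bounded at every finite place of $F$. So its invariant trace field is $F$ and its traces are algebraic integers. Hence it is arithmetic \cite[Theorem 8.3.2]{MR}, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Links}]
The complement of a hyperbolic link with $n$ crossings has volume at most $Cn$; see, for instance, the proof of \cite[Corollary 1.2]{LT}. As $n\ge2$, Theorem \ref{Thm:Main} gives the stated bound. By Reid's theorem \cite{Reid}, the figure-eight is the only knot with arithmetic complement.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFMS} U. Bader, D. Fisher, N. Miller and M. Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).

\bibitem{BO} Y. Benoist and H. Oh, \emph{Geodesic planes in geometrically finite acylindrical 3-manifolds}, Ergodic Theory Dynam. Systems 42 (2022).

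\bibitem{CM} C. Cao and G. R. Meyerhoff, \emph{The orientable cusped hyperbolic 3-manifolds of minimum volume}, Invent. Math. 146 (2001).

\bibitem{Dav} E. B. Davies, \emph{Heat kernel bounds, conservation of probability and the Feller property}, J. Anal. Math. 58 (1992).

\bibitem{Dod} J. Dodziuk, \emph{A lower bound for the first eigenvalue of a finite-volume negatively curved manifold}, Bol. Soc. Brasil. Mat. 18 (1987).

\bibitem{DGR} N. Dunfield, S. Garoufalidis and J. H. Rubinstein, \emph{Counting essential surfaces in 3-manifolds}, Invent. Math. 228 (2022).

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem{FLMS} D. Fisher, J.-F. Lafont, N. Miller and M. Stover, \emph{Finiteness of maximal geodesic submanifolds in hyperbolic hybrids}, J. Eur. Math. Soc. 23 (2021).

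\bibitem{Fur} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\RR^3$}, Ann. of Math. 192 (2020).

\bibitem{HZ} T. Hu and R. Zhang, \emph{Quantitative finiteness for maximal complex totally geodesic submanifolds of non-arithmetic ball quotients}, arXiv:2611.03514.

\bibitem{KM} J. Kahn and V. Markovic, \emph{Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. 16 (2012).

\bibitem{LT} M. Lackenby and A. Tsvietkova, \emph{Polynomially many surfaces of fixed Euler characteristic in a hyperbolic 3-manifold}, arXiv:2603.03716.

\bibitem{LP} K. Le and R. Palmer, \emph{Totally geodesic surfaces in twist knot complements}, Pacific J. Math. 319 (2022).

\bibitem{LM} E. Lindenstrauss and A. Mohammadi, \emph{Polynomial effective density in quotients of $\HH^3$ and $\HH^2\times\HH^2$}, Invent. Math. 231 (2023).

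\bibitem{MR} C. Maclachlan and A. W. Reid, \emph{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.

\bibitem{MM} G. Margulis and A. Mohammadi, \emph{Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{Mey} R. Meyerhoff, \emph{A lower bound for the volume of hyperbolic 3-manifolds}, Canad. J. Math. 39 (1987).

\bibitem{MO} A. Mohammadi and H. Oh, \emph{Isolations of geodesic planes in the frame bundle of a hyperbolic 3-manifold}, Compos. Math. 159 (2023).

\bibitem{Reid} A. W. Reid, \emph{Arithmeticity of knot complements}, J. London Math. Soc. 43 (1991).

\bibitem{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Sul} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem{Wolff} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).

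\end{thebibliography}

\end{document}
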